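\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\Wi}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\Ca}{\mathsf{C}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Gaps between Lyapunov exponents and Anderson localization in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, at arbitrarily weak disorder, the smallest positive Lyapunov exponent of the Anderson model on a cylinder is bounded below independently of the circumference. We also show that the model on \(\Z^2\) is exponentially and dynamically localized. The results hold for single site densities of bounded variation with a mild tail condition, including the uniform and Gaussian laws.

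The proof attaches to the model a resistor network whose energy decreases when a random phase is averaged out. Rare configurations of the potential, which trap a wave, supply the random phases.
\end{abstract}

\section{Introduction}

Guivarc'h and Raugi \cite{GR}, and Gol'dsheid and Margulis \cite{GM}, gave conditions under which the Lyapunov exponents of a product of random matrices are distinct. Their criteria do not say how far apart the exponents are. Lessa \cite{lessa}, extending work of Ledrappier \cite{ledrappier}, bounded each gap from below by an entropy. Drogin \cite{drogin} used this approach to obtain gaps of order \(1/W\) for \(2W\times 2W\) transfer matrices with a full Gaussian block.

Take instead the transfer matrices of the Anderson model on a cylinder of circumference \(W\), where only \(W\) diagonal entries are random. The scaling theory of \cite{AALR} predicts that the gap between the two middle exponents does not close as \(W\to\infty\), however weak the disorder. This is one form of the conjecture that all states of the model on \(\Z^2\) are exponentially localized.

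We prove both statements. In place of an entropy we use another quantity which is monotone under averaging, the Dirichlet energy of a scattering matrix.

\subsection{Preliminaries}

Throughout, \(\rho\) is a probability density of bounded variation with
\begin{equation}\label{rho}
\int(1+v^4)\,|d\rho(v)|<\infty .
\end{equation}
In particular \(\rho(v)\le C/(1+v^4)\). The condition is preserved by rescaling, so it does not restrict the strength of the disorder. The Anderson model on a graph is \(\Delta+V\), where \(\Delta\) is the adjacency operator and the \(V_x\) are independent with density \(\rho\). We write \(P\) for this product law on any set of sites.

Let \(\mathcal S=(-4,4)+\operatorname{supp}\rho\). The almost sure spectrum on \(\Z^2\) is \([-4,4]+\operatorname{supp}\rho\), which differs from \(\mathcal S\) by a discrete set.

Let \(h\) be the Anderson model on the cycle \(\Z/W\Z\). We denote by \(\chi_1\ge\dots\ge\chi_{2W}\) the Lyapunov exponents of independent copies of
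\[\begin{pmatrix}E-h&-1\\1&0\end{pmatrix}.\]
This matrix is symplectic, so \(\chi_{W+1}=-\chi_W\).

For \(z=a-i\gamma\) with \(\gamma>0\), let \(\Ca_z\) be the Cauchy law with center \(a\) and scale \(\gamma\). It is the harmonic measure of the lower half plane seen from \(z\), and we call \(\Ca_{-i}\) standard. We use two classical estimates. The first is Kolmogorov's inequality: if \(\phi\) is holomorphic on the lower half plane and \(\Im\phi\ge0\), then
\begin{equation}\label{kolmogorov}
\Ca_{-i}(|\phi|>\lambda)\le C|\phi(-i)|/\lambda .
\end{equation}
The second \cite{AM}, \cite[Chapter 8]{AW} is that on any finite graph \(G=(\Delta+V-E)^{-1}\) satisfies
\begin{equation}\label{twosite}
\E\left(|G(x,y)|^{1/2}\mid V_z,\ z\neq x,y\right)\le C .
\end{equation}

Distances in \(\Z^2\) are taken in the maximum norm, and \(D_r(a)=\Z^2\cap(a+[-r,r)^2)\). The Hilbert--Schmidt norm is \(\|\cdot\|_2\). Constants \(C,c>0\) may depend on \(\rho\) and \(E\).

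\subsection{Statement of main results}

\begin{theorem}[Gap between the middle exponents]\label{gaptheorem}
For every compact \(I\subset\mathcal S\) there are \(c>0\) and \(W_0\) such that
\[\chi_W-\chi_{W+1}\ge c\]
for all \(W\ge W_0\) and \(E\in I\).
\end{theorem}

\begin{theorem}[Localization in the plane]\label{localizationtheorem}
Let \(H=\Delta+V\) on \(\Z^2\). For every compact \(I\subset\mathcal S\) there are \(C,c>0\) such that
\[\E\sup_{t\in\mathbb R}\left|\langle\delta_y,e^{-itH}1_I(H)\delta_x\rangle\right|\le Ce^{-c|x-y|}\]
for all \(x,y\). Almost surely \(\ell^2(\Z^2)\) has an orthonormal basis of exponentially decaying eigenfunctions of \(H\).
\end{theorem}

At strong disorder, and near the edges of the spectrum, localization is classical \cite{FS,AM,AW}. For arbitrary disorder Bourgain \cite{bourgain} proved \(\chi_W\ge\exp(-CW\log^4W)\) on strips; see also \cite{BGV}. The recent preprint \cite{openai} establishes pure point spectral type on \(\Z^2\) for the uniform law at every disorder. Theorem \ref{localizationtheorem} gives in addition exponential decay and dynamical localization, for every density satisfying \eqref{rho}. We do not use \cite{openai}. We make no attempt to estimate the localization length, and singular laws are not covered.

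Several ingredients have precedents. Averaging a Cauchy potential produces a complex one, as observed by Lloyd \cite{lloyd}, and Sabot \cite{sabot} has recently related Cauchy potentials to the \(H^{2|2}\) model. Our absorbing sites are B\"uttiker's probes \cite{buttiker}. The equivalence of one single channel probe with an average over a phase, which underlies Lemma \ref{starmesh}, appears in \cite{PSFB}. The traps are lattice versions of the potentials of von Neumann and Wigner \cite{NW}. Comparing energies of nested squares is standard in homogenization \cite{AKM}. The last section adapts the finite volume criteria of \cite{ASFH} and the correlator estimates of \cite[Chapter 7]{AW}.

Part I shows that averaging over exactly uniform phases cannot create long range conductances without losing energy. Part II constructs a sequence of laws leading from a completely absorbing potential to \(P\), in which each step is such an average up to a small error. Part III carries a finite volume criterion along this sequence.

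\part{Networks and energy}

\section{Closing the sites of a network}

A \emph{network} is a symmetric unitary matrix \(B\) indexed by a finite set \(X\) of sites. Its conductances are \(g(x,y)=|B_{xy}|^2\), and we write \(g(S,y)\) and \(g(S,S')\) for their sums over sets. Let \(T_x=1-g(x,x)\). For a function \(f\) on \(X\) set
\[F_x=\sum_yg(x,y)|f(y)-f(x)|^2,\qquad \En(f)=\sum_xF_x,\]
\[\En_4(f)=\sum_{x,y}g(x,y)|f(y)-f(x)|^4 .\]
We call \(\En(f)\) the energy. If \(T_x>0\) let
\[q_x=F_x/T_x,\qquad m_x=\frac1{T_x}\sum_yg(x,y)(f(y)-f(x)).\]
Sites with \(T_x=0\) are called isolated, and are skipped in all the procedures below.

Fix a site \(w\) and a complex number \(|a|\le1\). Put \(\sigma=B_{ww}\), \(s=\sqrt{1-|a|^2}\) and \(\zeta=a/(1-a\sigma)\). The \emph{move} at \(w\) with parameter \(a\) replaces \(B\) by the symmetric matrix given, for \(x,y\ne w\), by
\[B'_{xy}=B_{xy}+\zeta B_{xw}B_{wy},\qquad B'_{xw}=\frac{sB_{xw}}{1-a\sigma},\qquad B'_{ww}=\frac{\sigma-\bar a}{1-a\sigma}.\]
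Equivalently, \(v'=B'u'\) when there are vectors \(u\) and \(v=Bu\) which agree with \(u'\) and \(v'\) off \(w\) and satisfy
\begin{equation}\label{splitter}
u_w=av_w+su'_w,\qquad v'_w=sv_w-\bar au'_w .
\end{equation}
These relations give \(|v_w|^2-|u_w|^2=|v'_w|^2-|u'_w|^2\), so \(B'\) is a network.

When \(|a|=1\) the move imposes \(u_w=av_w\) and isolates \(w\). We say that it \emph{closes} \(w\). By this description, the result of closing several sites does not depend on the order. Given \(\Cl\subset X\), let \(B^{\Cl}\) be the network on \(X\setminus\Cl\) obtained by closing the sites of \(\Cl\) with independent uniform phases.

A \emph{random move} has a parameter with uniform argument. Its site and modulus may depend on earlier moves. A move with parameter \(a\), followed by closing the same site with phase \(z\), amounts to closing it with phase \((a+z)/(1+\bar az)\). By rotational symmetry, a bounded number of random moves at sites of \(\Cl\) therefore leaves the law of \(B^{\Cl}\) unchanged.

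\begin{lemma}[Averaged star-mesh transformation]\label{starmesh}
For a random move at \(w\) let \(\theta=|a|^2T_w/(1-|a\sigma|^2)\). Then for \(x,y\neq w\)
\[\E g'(x,y)=g(x,y)+\theta\frac{g(x,w)g(w,y)}{T_w},\qquad \E g'(x,w)=(1-\theta)g(x,w).\]
In particular no \(T_x\) increases in expectation, and \(\E\En'(f)=\En(f)-2\theta T_w|m_w|^2\). For real \(f\) and \(x\ne w\),
\begin{equation}\label{Fdrift}
\E F'_x=F_x+\theta g(x,w)\big(q_w-2(f(x)-f(w))m_w\big).
\end{equation}
Finally, for real \(f\) there is a number \(|\alpha|\le8F_w\) such that, for every \(|a|=1\),
\begin{equation}\label{sinusoid}
\En'(f)=\En(f)-2T_wm_w^2+\Re(\alpha\zeta).
\end{equation}
\end{lemma}

\begin{proof}
Expanding \(\zeta\) in powers of \(a\) gives \(\E\zeta=\E\zeta^2=0\) and \(T_w\E|\zeta|^2=\theta\). The formulas for the conductances follow, and the other expectations are obtained by summing them.

For \eqref{sinusoid} assume \(f(w)=0\) and put \(b_x=B_{xw}\). Unitarity gives \(\sum_{y\ne w}\bar B_{xy}b_y=-\sigma\bar b_x\) for \(x\neq w\). Hence
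\[\En'(f)=\En(f)-2F_w-4\Re\big(\zeta(\sigma F_w+\alpha_0)\big)+2T_w^2|\zeta|^2(q_w-m_w^2),\]
where \(\alpha_0=\sum_{x,y\ne w}\bar B_{xy}b_xb_yf(x)f(y)\) has modulus at most \(F_w\). Now use \(T_w|\zeta|^2=1+2\Re(\zeta\sigma)\), which holds when \(|a|=1\).
\end{proof}

Fix \(\Cl\) and a real \(f\). The \emph{deficit} \(\df\) of \(B\) is its energy minus the expected energy of \(B^{\Cl}\). If random moves in \(\Cl\) lead to a network with deficit \(\df'\), then
\begin{equation}\label{deficit}
\df=2\,\E\sum\theta T_wm_w^2+\E\df',
\end{equation}
where the sum is over the moves. In particular \(\df\ge0\).

Let \(\En_{\Cl}=\sum_{x\in\Cl}F_x\). Conductances within \(X\setminus\Cl\) increase in expectation, so \(\df\le2\En_{\Cl}\). Let \(\lambda_w=g(X\setminus\Cl,w)/T_w\), and let \(m'\) be the contribution of \(X\setminus\Cl\) to \(m_w\), so that \(m'^2\le\lambda_wq_w\). By \eqref{Fdrift}, a random move at \(w\in\Cl\) gives
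\begin{equation}\label{leak}
\E\En'_{\Cl}-\En_{\Cl}=-\theta T_w\big(\lambda_wq_w+2m_w(m_w-m')\big)\le-\tfrac12\theta\lambda_wF_w .
\end{equation}

\section{Long range conductances and loss of energy}

In this section \(f\) takes values in \([0,1]\). Our goal is the following.

\begin{proposition}[Long range conductances cost energy]\label{core}
For every \(\epsilon>0\) there is \(\epsilon'>0\) with the following property. For any network and any \(\Cl\), if \(\En(f)\le1/\epsilon\), \(\En_4(f)\le\epsilon'\) and \(\df\le\epsilon'\), then \(B^{\Cl}\) satisfies \(\E\min(1,\En_4(f))\le\epsilon\).
\end{proposition}

We will choose moves which reduce \(\Cl\) to a bounded number of relevant sites without creating long range conductances. A computation with three sites then shows that these sites carry almost no energy.

\subsection{Choosing the moves}

For \(0<r\le1\) let \(\mathcal T_r=\En(f)-\En(re^{if/r})\). Up to absolute constants this is \(\sum g(x,y)\min(t^2,t^4/r^2)\), where \(t=f(x)-f(y)\). Define the \emph{activity} of a sequence of random moves as \(\mathcal A=\E\sum\theta T_wq_w^2\).

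The value of \(|m_w|\) for the function \(re^{if/r}\) is at most \(|m_w|+q_w/2r\), computed for \(f\). So Lemma \ref{starmesh} and \eqref{deficit} give, after the moves,
\begin{equation}\label{tail}
\E\mathcal T'_r\le\mathcal T_r+\df+\mathcal A/r^2 .
\end{equation}

\begin{lemma}[Closing the site of shortest range]\label{greedy}
For \(\delta>0\) let \(\Phi_\delta=\sum_{x\in\Cl}\delta^2T_xF_x/(F_x+\delta T_x)\), so that \(0\le\Phi_\delta\le\delta\En_{\Cl}\). Closing \(w\in\Cl\) at random increases \(\Phi_\delta\) by at most \(\delta F_w\) in expectation. If \(q_w\le\delta\) and \(q_w\) is minimal in \(\Cl\), it decreases \(\Phi_\delta\) by at least \(T_wq_w^2/4\) in expectation.

Consequently, the expectation of \(\En_4(f)\) in \(B^{\Cl}\) is at most \(C(\En_4(f)+\En_{\Cl})\).
\end{lemma}

\begin{proof}
The function \(\psi(T,F)=\delta^2TF/(F+\delta T)\) is concave and increasing in each variable. With \(q=F/T\), its derivative in \(F\) is \(h(q)=\delta^3/(q+\delta)^2\le\delta\), and
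\[\psi=Fh(q)+T\delta^2q^2/(q+\delta)^2 .\]
Put \(t_x=f(x)-f(w)\). By Jensen's inequality and \eqref{Fdrift}, the expected change of \(\Phi_\delta\) is at most
\[-\psi(T_w,F_w)+\sum_{x\in\Cl\setminus\{w\}}h(q_x)g(x,w)(q_w-2t_xm_w)_+ .\]
Since \((q_w-2t_xm_w)_+\le(q_w-t_xm_w)^2/q_w\), one has \(\sum_{x\neq w}g(x,w)(q_w-2t_xm_w)_+\le F_w\). The two assertions follow from \(h(q_x)\le\delta\) and \(h(q_x)\le h(q_w)\) respectively.

For the consequence take \(\delta=1\) and always close a site with minimal \(q_w\). The activity is at most \(4\En_{\Cl}\), and \eqref{tail} applies with \(r=1\).
\end{proof}

\begin{lemma}[Concentration on few sites]\label{sampling}
Let \(0<\kappa\le\tau\le1\) and \(\Theta=\sum_{x\in\Cl}T_x\). There are random moves in \(\Cl\), with activity at most \(\tau\Theta\), after which \(\E\sum_{x\in\Cl}\min(T_x,\kappa)\le2\Theta\sqrt{\kappa/\tau}\).
\end{lemma}

\begin{proof}
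Visit each \(w\in\Cl\) once. If the current value \(T\) of \(T_w\) is less than \(\tau\), make a random move with \(1-|a|^2=T/\tau\). Then \(\theta\le\tau\). The new value of \(T_w\) is \(T^2/(\tau|1-a\sigma|^2)\), and \(|1-a\sigma|\ge|\arg(a\sigma)|/\pi\). Hence
\[\E\min(T'_w,\kappa)\le\int_0^\infty\min\left(\frac{T^2}{\tau t^2},\kappa\right)dt=2T\sqrt{\kappa/\tau}.\]
If \(T\ge\tau\) the same bound holds with no move. To conclude, use \(q_w\le1\) and the fact that \(T_w\) and \(\min(T_w,\kappa)\) are supermartingales.
\end{proof}

\subsection{Three sites}

Regard \(f\) as a diagonal matrix and let \(M=B^*fB-f\). Then \(\|M\|\le1\), \(BM=[f,B]\) and \(M_{xx}=T_xm_x\).

\begin{lemma}\label{threesites}
For all \(x,y,w\in\Cl\) one has \(|M_{xy}B_{xw}B_{wy}|\le5\df^{1/4}\).
\end{lemma}

\begin{proof}
The form \(\langle u,Mu\rangle=\sum f(x)(|v_x|^2-|u_x|^2)\) is preserved by \eqref{splitter}. So a move at \(w\ne x,y\) gives
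\begin{equation}\label{Mmove}
M'_{xy}=M_{xy}+\zeta M_{xw}B_{wy}+\bar\zeta\bar B_{wx}M_{wy}+|\zeta|^2\bar B_{wx}B_{wy}M_{ww}.
\end{equation}
We use random moves with \(|a|=1/2\), for which \(|\zeta|\le1\), \(\E|\zeta|^2\ge1/4\) and \(\E\df'\le\df\).

Closing \(x\) first in \eqref{deficit} shows that \(2M_{xx}^2\le\df\). Now move at \(y\ne x\). By \eqref{Mmove} the variable \(2\Re(\zeta M_{xy}B_{xy})\) has \(L^2\) norm at most \(3\sqrt{\df/2}\). Therefore
\[|M_{xy}B_{xy}|\le3\sqrt{\df}.\]
These two bounds prove the lemma unless \(x,y,w\) are distinct.

In that case put \(b=|B_{xw}B_{wy}|\) and move at \(w\). The two bounds give \(b|M'_{xy}-M_{xy}|\le7\sqrt\df\). In \(L^2\), the variable \(M'_{xy}B'_{xy}\) has norm at most \(3\sqrt\df\), while \(B'_{xy}\) has norm at least \(b/2\). Hence \(b^2|M_{xy}|\le20\sqrt\df\), and the lemma follows because \(|M_{xy}|\le1\).
\end{proof}

\subsection{Proof of Proposition \ref{core}}

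Write \(\En\) for the initial energy. We choose a large integer \(N\) depending on \(\epsilon\), and then \(\epsilon'\) depending on \(N\).

Let \(\delta_j=N^{j-N-1}\). For \(j=1,\ldots,N\), stage \(j\) repeats the following rule as long as it applies. If some site of \(\Cl\) has \(q_w\le\delta_j\), close one with minimal \(q_w\). Otherwise, close a site of \(\Cl\) with \(q_w\le N\delta_j\lambda_w\).

Let \(\Pi_j\) be the expectation of \(\sum\lambda_wF_w\) over stage \(j\). By \eqref{leak}, \(\sum\Pi_j\le2\En\). For a closing of the second kind, both \(T_wq_w^2\) and \(\delta_jF_w\) are at most \(N\delta_j\lambda_wF_w\). So by Lemma \ref{greedy} the activity of stage \(j\) is at most \(4\delta_j\En+5N\delta_j\Pi_j\).

Choose \(j\) with \(\Pi_j\le2\En/N\), put \(\delta=\delta_j\), and stop after stage \(j\). The total activity so far is at most \(C\delta\En\), and every \(x\in\Cl\) satisfies
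\[T_x\le F_x/\delta,\qquad g(X\setminus\Cl,x)\le F_x/(N\delta).\]
Now apply Lemma \ref{sampling} with \(\tau=\delta^2\) and \(\kappa=\delta^4/N^2\). In the resulting network put \(r^2=\delta\sqrt N\) and
\[Z=r^2g(\Cl,X\setminus\Cl)+\sum_{x\in\Cl}\min(T_x,\kappa)+\mathcal T_r .\]
The quantity \(g(\Cl,X\setminus\Cl)=\En(1_{\Cl})/2\) is a supermartingale. Together with \eqref{tail}, this gives \(\E Z\le C/(\epsilon\sqrt N)\) when \(\epsilon'\) is small.

Let \(Y=\{x\in\Cl:T_x\ge\kappa\}\), so that \(|Y|\le Z/\kappa\) and \(r^2\|B_{YY^c}\|_2^2\le Z\). Let \(K=[f,B]\), and let \(K^0\) have entries \(r\sin((f(x)-f(y))/r)B_{xy}\). Then \(\|K^0\|\le r\) and \(\|K-K^0\|_2^2\le CZ\). It follows that
\[\En_{\Cl}\le\|K_{YY}\|_2^2+CZ.\]
Since \(K=BM\) and \(M=B^*K\), it also follows that
\[\|K_{YY}-B_{YY}M_{YY}\|_2=\|B_{YY^c}M_{Y^cY}\|_2\le C\sqrt Z .\]
Take the inner product with \(K_{YY}\), and use \(|K_{wy}|\le|B_{wy}|\) and Lemma \ref{threesites}. If \(\df'\) is the current deficit, we obtain
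\[\En_{\Cl}+\En_4(f)\le CZ+C(Z/\kappa)^3\df'^{1/4}.\]
Since \(\E\df'\le\epsilon'\), the right side is as small as we wish with probability as close to one as we wish. The last assertion of Lemma \ref{greedy} concludes the proof.\qed

\part{Traps and approximation of the potential}

From now on \(E\in\mathcal S\) is fixed.

\section{Absorbing potentials}\label{systems}

Let \(H\) be a complex symmetric matrix with \(\Im H=-\Gamma\), where \(\Gamma\ge0\) is diagonal, and let \(G=H^{-1}\). Then \(\Im G=G^*\Gamma G\). It follows that
\[B=1+2i\Gamma^{1/2}G\Gamma^{1/2}\]
is a network, and that \(\|G_{NN}\|\le1\) if \(\Gamma\ge1\) on \(N\).

In our examples \(H\) restricts to \(\Delta+U-E\) on a finite set \(\Omega\subset\Z^2\), where \(\Im U\le0\). A site is a \emph{probe} if \(\Im U_x<0\), and it is \emph{open} if \(U_x=-i\). A \emph{lead}, on an edge from \(x\in\Omega\) to \(\Z^2\setminus\Omega\), is an extra site with diagonal entry \(-i\) which is coupled only to \(x\), with weight one. We regard it as located at \(x\). Test functions \(f\) always take the same value at a lead as at its site.

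Suppose that \(U_w=a-i\gamma\), \(\psi=G\Gamma^{1/2}u\) and \(v=Bu\). Then \(\psi\) satisfies the homogeneous equation at \(w\) with the real potential \(a+\gamma\omega\) exactly when \(u_w=\frac{\omega+i}{\omega-i}v_w\). Hence \emph{closing a probe of potential \(z\) with a uniform phase is the same as giving it a real potential of law \(\Ca_z\)}.

For the rest of this part the setting is as follows. The number \(\ell\) is a large power of two, a \emph{tile} is a square of the grid \(2\ell\Z^2\), and \(\Omega\) is a union of tiles. There are at most two \emph{holes}. These are squares made of tiles, disjoint from \(\Omega\) and at least two tiles apart. Sites of \(\Omega\) adjacent to a hole are \emph{contacts}, and may be coupled arbitrarily to sites outside \(\Omega\). Every other site of \(\Omega\) has a lead on each of its boundary edges and no further outside couplings.

The rest of \(H\) is fixed and arbitrary, provided \(H\) is invertible when \(\Omega\) is open. A null vector vanishes at all probes, so \(\det H\) is a polynomial in \(U\) with no zeros where \(\Im U<0\). The inverses used below therefore exist almost surely.

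Let \(\Di(f)\) be the sum of \(|f(x)-f(y)|^2\) over the edges of \(\Omega\), and let \(\En_0(f)\) be the energy when \(\Omega\) is open. From \([f,G]=-G[f,H]G\) we get
\begin{equation}\label{initial}
\En_0(f)\le8\Di(f)\quad\text{if \([f,H]\) is supported in }\Omega\times\Omega .
\end{equation}

The purpose of this part is to prove:

\begin{proposition}[Approximating laws]\label{laws}
There is a constant \(D\) such that, for every \(\epsilon>0\), there are laws \(\nu_0,\nu_1,\ldots\) for \(U\) with the following properties. Under \(\nu_k\) the tiles are independent and identically distributed, for a tile size which at each step stays the same or doubles.
\begin{enumerate}
\item Under \(\nu_0\) all sites are open. For large \(k\), the law of a tile is within \(\exp(-k^{21/20})\) of \(P\) in total variation. At a boundary site of a tile, the conditional law of the potential is always a mixture of \(\rho\) and \(\delta_{-i}\).
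\item For all \(f\) one has \(\E_{\nu_k}\En(f)\le D(\En_0(f)+\Di(f))\).
\item Some probes of \(\nu_k\) can be marked, independently and by the same rule in each tile, so that the law \(\tilde\nu_k\) obtained by closing them satisfies, for all \(f\),
\[|\E_{\nu_{k+1}}\En(f)-\E_{\tilde\nu_k}\En(f)|\le\epsilon(\En_0(f)+\Di(f)).\]
\end{enumerate}
\end{proposition}

We write \(\lesssim\) for inequality up to a factor \(C\ell^C\).

\subsection{Changing the law at one site}

Fix constants \(a\in\mathbb R\) and \(b>0\). For \(z_0=a-i\gamma\) with \(\gamma\) small, let \(\mu_{z_0}\) be the probability proportional to \((1-(v-a)^2/b^2)_+\,d\Ca_{z_0}(v)\).

\begin{lemma}\label{onesite}
Let the potentials off \(x\) be random and independent of \(U_x\). Let \(\en(\mu)\) be the expected energy when \(U_x\) has law \(\mu\), and let \(\bar F(z)\) be the expectation of \(F_x\) when \(U_x=z\). With suprema over \(-1\le\Im z<0\),
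\begin{align*}
|\en(\rho)-\en(\delta_{-i})|&\le C\sup(1+|z|)^{-4}\bar F(z),\\
|\en(\mu_{z_0})-\en(\Ca_{z_0})|&\le C\gamma\log(1/\gamma)\sup\bar F(z),\\
|\en(\mu_{z_0})-\en(\delta_{z_0})|&\le C\sup\bar F(z).
\end{align*}
\end{lemma}

\begin{proof}
We may take \(f\) real. Fix the other potentials. Either \(x\) is isolated and the energy does not depend on \(z\), or
\[G(x,x)=\frac1{z-\Sigma},\qquad F_x=F(z)=\frac{n|\Im z|}{|z-\Sigma|^2},\]
where \(\Im\Sigma>0\) and \(\Sigma,n\) do not depend on \(z\). Apply \eqref{sinusoid} to the network with \(x\) open. The real potential \(v\) corresponds to \(\zeta=(\Sigma+i)^2k(v)/2i\), where
\[k(z)=\frac1{z-\Sigma}+\frac1{\Sigma+i}=\frac{z+i}{(z-\Sigma)(\Sigma+i)}.\]
So the energy at \(v\) is a constant plus \(\Re(\alpha' k(v))\), with \(|\alpha'|\le4n\). The constant is within \(2F(-i)\) of the energy at \(-i\).

Let \(\phi\) be an integrable function with \(\int(1+v^2)|d\phi|<\infty\). Integrate by parts, using the primitive of \(k\) along the segment \(z_s=sv-i(1-s)\). This gives
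\begin{equation}\label{bv}
n\left|\int\phi k\,dv\right|\le\int(1+v^2)\int_0^1\sqrt{\frac{F(z_s)F(-i)}{1-s}}\,ds\,|d\phi(v)| .
\end{equation}
The first assertion follows from \eqref{rho} and the Cauchy--Schwarz inequality.

For the second, a direct computation gives
\[\Ca_{z_0}=(1-\gamma')\mu_{z_0}+\gamma\Ca_{a-i}+\phi\,dv,\qquad |\gamma'|+\int(1+v^2)|d\phi|\le C\gamma .\]
Thus \((1-\gamma')(\mu_{z_0}-\Ca_{z_0})=\gamma'\Ca_{z_0}-\gamma\Ca_{a-i}-\phi\,dv\). The last term is handled by \eqref{bv}. For the other two, use \(\int k\,d\Ca_z=k(z)\) and
\[n|k(a-i)|=|a|\sqrt{F(a-i)F(-i)},\qquad n|k(z_0)-k(a-i)|\le\int_\gamma^1F(a-is)\frac{ds}s .\]
The third assertion follows from the second, because closing a probe lowers the expected energy by at most \(2F_x\).
\end{proof}

\subsection{Flux into a set}

The \emph{window} of a tile is its connected component in the intersection of \(\Omega\) with the surrounding \(3\times3\) array of tiles. Fix a window \(\Wi\), the potential outside it, and a \emph{source} \(y\), meaning a site which is neither in \(\Wi\) nor a lead of \(\Wi\).

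Put \(u=G\Gamma^{1/2}\delta_y\). The \emph{flux} into \(N\subset\Wi\) is \(g(N,y)=4\sum_{x\in N}\Gamma_x|u(x)|^2\). Let \(\mathsf M(N)\) be its expectation when \(N\) is open and \(\Wi\setminus N\) has law \(P\).

An entry of \(B\) is a bounded holomorphic function of the potentials at the other sites. So \(g(N,y)\) is plurisubharmonic in the potentials on \(\Wi\setminus N\). Since \(g(N,y)=1-\sum_{x\notin N}g(x,y)\), it is plurisuperharmonic in the potentials on \(N\).

For a square \(Q\) let \(\partial Q\) be its outermost layer of sites.

\begin{lemma}[Comparison of fluxes]\label{flux}
Let \(N\subset N'\subset\Wi\), and let \(x\) belong to the central tile.
\begin{enumerate}
\item[(a)] \(\mathsf M(N)\lesssim\mathsf M(N')\). This also holds conditionally on the potential off \(N'\).
\item[(b)] \(\mathsf M(N)\lesssim\sum_{s\in N}\mathsf M(s)\).
\item[(c)] \(\mathsf M(x)\lesssim\sum_Q\mathsf M(Q\setminus\partial Q)\), where \(Q\subset\Wi\) runs over the squares of either one of the grids \(\ell\Z^2\) and \(2\ell\Z^2\).
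\item[(d)] Replace \(P\) by a measure which, after its probes are closed, has density at most \(K\) with respect to the product of standard Cauchy laws. Then the integral of the flux into the open set \(N\) is at most \(K\mathsf M(\Wi)\). If \(x\) has potential \(z\) with \(|\Im z|\le1\), the integral of the flux into \(x\) is at most \(CK(1+|z|)^4\mathsf M(\Wi)\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let \(n=|N'\setminus N|\) and \(\rho^*(v)=\sup_{|t|\le1/n}\rho(v+t)\). Then \(\int\rho^*\le1+C/n\), so the product of \(n\) copies of \(\rho^*\) has bounded mass. Give \(V'\) this product measure and let \(t\) be standard Cauchy. The law \(P\) on \(N'\setminus N\) is at most \(Cn\) times the distribution of \(V'+t\). By superharmonicity we may replace \(t\) by \(-i\). By the resolvent identity, the flux into \(N'\) is then at most \((1+\max|V'|)^2\) times its value when \(N'\) is open.

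(b) Condition on the potential off \(N\). Let \(u^N\) be the solution with \(N\) open, \(u\) the solution with potential \(V\) on \(N\), and \(u^s\) the one in which only \(s\) is then opened. One has
\[\|u^N\|_N\le(2+\max_N|V|)\|u\|_N,\qquad u(s)=\big(1-(V_s+i)G(s,s)\big)u^s(s).\]
With probability at least \(1/2\), all \(|V_s|\) and \(|G(s,s)|\) are at most \(C|N|\). This proves (b).

(c) Let \(x'\in\Omega\) be a neighbor of \(x\) which is not a contact, and let \(N\) consist of \(x'\) and its neighbors in \(\Omega\). The equation at \(x'\) bounds \(u(x)\) by the other values of \(u\) on \(N\). So (a) and the proof of (b) give \(\mathsf M(x)\lesssim\sum_{s\in N\setminus\{x\}}\mathsf M(s)\).

The square containing \(x\) cannot share both a horizontal and a vertical side with the holes. Say it shares no horizontal side. Apply the last inequality ten times, always taking for \(x'\) the horizontal neighbor in the direction which leads from \(x\) towards the center of its square. The resulting sites are at distance at least ten from the vertical grid lines. For those which lie on some \(\partial Q\), one more application in the vertical direction leads into \(Q\setminus\partial Q\).

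(d) By subharmonicity we may close the probes. We then pass to standard Cauchy laws at the cost of a factor \(K\), and open the sites by superharmonicity. This proves the first statement.

It reduces the second to the case where \(\Wi\setminus\{x\}\) is open. There \(\Im\Sigma=\sum_{s\ne x}\Gamma_s|G(s,x)/G(x,x)|^2\ge c\), by the equation at the neighbor \(x'\) found in (c). Changing \(U_x\) from \(-i\) to \(z\) multiplies \(u(x)\) by \((\Sigma+i)/(\Sigma-z)=O(1+|z|)\), or by \(1\) if \(G(x,x)=0\). So it multiplies \(\|u\|_{\Wi}\) by at most \(C(1+|z|)^2\).
\end{proof}

\section{Traps}

Closing a probe produces a Cauchy potential, whose tails we must cut off. By Lemma \ref{onesite} this costs about \(\gamma\) times the flux. We now place the probe inside a configuration which amplifies incoming waves, so that the energy it carries is much larger than this cost. Put \(\eta=\exp(-\log^2\ell)\).

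\begin{proposition}[Traps]\label{traps}
There are \(C_1,c_1,b>0\) and \(a\in\mathbb R\) with the following property. Let \(Q\) be a square of large side \(\ell\), with central site \(x_Q\), and let \(\gamma_\ell=e^{-C_1\ell}\) and \(z_0=a-i\gamma_\ell\). There is a law \(\pi_\ell\) for the potential on \(Q\) such that:
\begin{enumerate}
\item The only probe is \(x_Q\), with potential \(z_0\). The potential on \(\partial Q\) has law \(P\) and is independent of the rest. Let \(\bar\pi_\ell\) and \(\beta_\ell\) be obtained by giving \(x_Q\) the law \(\Ca_{z_0}\) and \(\mu_{z_0}\) respectively. Then \(\beta_\ell\le e^{\ell^4}P\) and \(\bar\pi_\ell\le e^{\ell^4}\Ca_{-i}^{\otimes Q}\).
\item Fix the potential off \(Q\) and a source \(y\), and write \(g^o(N,y)\) for the flux when \(N\) is open. Then \(\E_{\pi_\ell}g(x_Q,y)\lesssim g^o(Q,y)\), even if \(z_0\) is replaced by any other potential.
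\item With the same notation,
\[\E_Pg^o(Q\setminus\partial Q,y)\lesssim\gamma_\ell^{-1}e^{-c_1\ell}\,\E_{\pi_\ell}g(x_Q,y)+\eta\,g^o(Q,y).\]
\end{enumerate}
\end{proposition}

\subsection{Chains}

A \emph{chain of strength \(\delta\)} for a matrix is a sequence of distinct sites such that the entries between consecutive sites have modulus at least \(\delta\).

\begin{lemma}\label{bridge}
Let \(x,x'\) be adjacent sites with bounded potentials, all of whose neighbors lie in \(\Omega\). They are joined by a chain of strength \(c\) for \(G\) which consists of neighbors of \(x\) or \(x'\).
\end{lemma}

\begin{proof}
Let \(Y\) be the set of sites reached from \(x\) by such chains. If \(x'\notin Y\), then
\[1=(1_YH-H1_Y)(x,x')=(H[G,1_Y]H)(x,x').\]
The right side is a sum of at most \(25\) terms of size \(O(c)\). This is impossible for small \(c\).
\end{proof}

The next lemma says that chains survive the closing of their sites, even when events are weighted by flux.

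\begin{lemma}[Persistence of chains]\label{persistence}
In a network let \(S,N\) be disjoint sets, \(n=|N|\), and \(y\notin S\cup N\). Suppose that \(x,x'\in S\) are joined by a chain of strength \(c_0\) for \(B\) whose other sites lie in \(N\). Let \(B'=B^N\). Then for small \(\eta\)
\[\E\left(g'(S,y)1_{|B'_{xx'}|<c\eta^n}\right)\le C\eta\,g(S\cup N,y),\]
where \(c,C\) depend only on \(n\) and \(c_0\).
\end{lemma}

\begin{proof}
Let \(Z\) be the diagonal matrix of phases. Then \(p=B'_{xx'}\det(1-ZB_{NN})\) is a polynomial which is affine in each phase. It is not zero, because a shortest chain of nonzero entries gives a nonzero Taylor coefficient of \(B'_{xx'}\). By compactness the Euclidean norm of its coefficients satisfies \(\|p\|\ge c\).

Close the sites one at a time. Closing \(w\) with phase \(z\) replaces \(p=p_0+zp_1\) by
\[p'=\frac{p_0+zp_1}{1-z\sigma}=p_0+\zeta p_2,\qquad p_2=p_1+\sigma p_0 .\]
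Call the step bad if \(\|p'\|<\eta\|p\|\). By the first expression this has probability \(O(\eta)\).

The same holds under the probability \(T_w|\zeta|^2dz\), for which \(\zeta\) is uniform on a circle of radius \(1/T_w\). Indeed, if \(\|p_2\|\le T_w\|p\|/10\) the step cannot be bad. Otherwise the bad values of \(\zeta\) form a set of diameter at most \(20\eta/T_w\).

The flux into \(S\) and the remaining sites of \(N\) is multiplied in this step by at most \(2+2T_w|\zeta|^2\), and it is a supermartingale throughout. So each step contributes at most \(C\eta\,g(S\cup N,y)\) to the expectation in the statement.
\end{proof}

\subsection{Proof of Proposition \ref{traps}}

\subsubsection{Construction}

Since \(\rho\) has bounded variation and \(E\in\mathcal S\), there is a point \(v_0\) near which \(\rho\) is bounded below and such that \(E-v_0=4\cos k\in(-4,4)\setminus\{0\}\), with \(k/\pi\) rational. Choose \(\alpha\) so that the periodic sequence \(\cos(kn+\alpha)\) has no zeros. Take \(x_Q\) as the origin and set
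\[\psi(x)=e^{-b|x|}\cos(kx_1+\alpha)\cos(kx_2+\alpha),\qquad V^0=E-\frac{\Delta\psi}{\psi}.\]
Then \(V^0=v_0+O(b)\). We fix a small \(b\) and put \(a=V^0(0)\).

Let \(Q_1=Q\setminus\partial Q\), \(Q_0=\{|x|\le\ell/8\}\) and \(A=Q_1\setminus Q_0\). Let \(N\) be the set of sites of \(\partial Q\) within distance five of a corner, \(n=|N|\), and \(\kappa=\eta^{n+4}\).

Choose \(t\) uniformly in \([-b,b]\), and choose \(S\) uniformly among the subsets of \(A\) with at most \(\ell^{3/4}\) elements. Put the potential \(V^0\) on \(Q_0\) and \(v_0+t+\kappa1_S\) on \(A\). Add \(-i\gamma_\ell\) at the origin, and add independent uniform variables in \([0,\gamma_\ell]\) at the other sites of \(Q_1\). With the law \(P\) on \(\partial Q\), this defines \(\pi_\ell\). Property 1 holds because the densities involved are at most \((C/\gamma_\ell)^{\ell^2}\).

\begin{claim}\label{interior}
Let \(Q_1\subset Q_2\subset Q\). For potentials on \(Q_2\) which have bounded real part and imaginary part \(-1\) off \(Q_0\), and are arbitrary on \(Q_0\), the fluxes into \(Q_2\) agree up to a constant factor.
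\end{claim}

\begin{proof}
Let \(u,u'\) be the solutions for two such potentials, and let \(\chi\) vanish on \(\{|x|\le\ell/8+1\}\) and equal one elsewhere. The vector \(H'(u'-\chi u)\) is supported in \(Q_2\setminus Q_0\) and has norm at most \(C\|u\|_{Q_2\setminus Q_0}\). So \(\|u'\|_{Q_2\setminus Q_0}\le C\|u\|_{Q_2\setminus Q_0}\). The identity \(\Im\langle(1-\chi)u',H'u'\rangle=0\) bounds the flux into \(Q_0\) by \(C\|u'\|_A^2\).
\end{proof}

For property 2, bound the law of \(t\) by a multiple of \(\Ca_{-i}\) and replace \(t\) by \(-i\) using superharmonicity. Then apply Claim \ref{interior} and Lemma \ref{flux}(a).

\subsubsection{Short chains in the annulus}

Keep the real potential \(V^0\) on \(Q_0\). Let \(G^1\) be the Green function with \(A\) open, and \(G_t\) the one with potential \(v_0+t\) on \(A\). The lattice equation has no nonzero solution supported in \(Q_0\). So \(G^1\) exists, and \(G_t\) exists for almost every \(t\). By \eqref{kolmogorov} and polarization, for at least half of the values of \(t\),
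\begin{equation}\label{typical}
|G_t(x,x')|\le\ell^5\quad\text{for all }x,x'\in A .
\end{equation}

Let \(Z\) consist of the four corners of \(Q_1\) and their neighbors in \(Q_1\). Let \(A^\circ\) be the set of sites of \(A\) whose neighbors all lie in \(A\). Any solution of the homogeneous equation on \(A^\circ\) satisfies
\begin{equation}\label{inward}
\max_{A\setminus Z}|u|\le C\max_{A^\circ}|u| .
\end{equation}

Call the potential on \(\partial Q\) \emph{good} if each site of \(Z\) is joined to \(A\setminus Z\) by a chain in \(A\) of strength \(\eta^{n+1}\) for \(G^1\). When \(A\cup N\) is open, Lemma \ref{bridge} gives such chains in \(A\cup N\), of bounded length and strength \(c\). Apply Lemma \ref{persistence} to each portion between consecutive visits to \(A\), and use \(\rho\le C\,\Ca_{-i}\). With Claim \ref{interior} and Lemma \ref{flux}(a) we obtain
\begin{equation}\label{notgood}
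\E_P\left(g^o(Q_1,y)1_{\text{not good}}\right)\lesssim\eta\,g^o(Q,y).
\end{equation}

\begin{claim}\label{shortchains}
If the potential on \(\partial Q\) is good and \eqref{typical} holds, then any two sites of \(A^\circ\cup Z\) are joined by a chain in \(A\) of strength \(\eta^{n+3}\) for \(G_t\) with at most \(\ell^{3/4}\) sites.
\end{claim}

\begin{proof}
For \(Y\subset A\), with all matrices restricted to \(A\) and \(\lambda=v_0+t+i\),
\[[G^1,1_Y]=(1+\lambda G^1)[G_t,1_Y](1+\lambda G^1).\]
So the set reached from a site of \(Z\) by chains in \(A\) of strength \(\eta^{n+2}\) for \(G_t\) cannot be contained in \(Z\). Applying \eqref{inward} to a column of \(G_t\), we join each site of \(Z\) to \(A^\circ\) in a bounded number of steps.

Next consider a horizontal segment in \(A\) at distance at least \(3\ell^{2/3}\) from the complement of \(A\). In suitable coordinates it runs from \((0,0)\) to \((h,0)\), and we assume \(h\geq 2\). We show that \(G_t\) has an entry of modulus at least \(\ell^{-2}\) joining sites within \(2\ell^{2/3}\) of its two ends.

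Suppose that \(E'=E-v_0-t\) is positive; the other case follows on multiplying by \((-1)^{x_1+x_2}\). Define \(\xi(s)\in(0,\pi)\) near \(s=0\) by \(2\cos\xi(s)+2\cos s=E'\). For a fixed smooth bump function \(\phi\) let
\[w(x)=\int\phi(s)\exp\left(i\xi(s/\sqrt\ell)x_1+isx_2/\sqrt\ell\right)ds .\]
Then \(\Delta w=E'w\). Since \(\xi'(0)=0\), integration by parts gives \(|w(x)|\le C_j(1+|x_2|/\sqrt\ell)^{-j}\) for \(|x_1|\le\ell\) and every \(j\). By Plancherel's theorem,
\[\sum_{x_2}\Im\left(\overline{w(-1,x_2)}\,w(0,x_2)\right)\ge c\sqrt\ell .\]

Let \(\chi\) be the indicator of \([0,h]\times[-\ell^{2/3},\ell^{2/3}]\). Then \(H(\chi w)=r_1+r_2+O(\ell^{-100})\), where \(r_1,r_2\) are bounded and supported along the left and right sides, and the error is supported in \(A\). The last display gives \(\Im\langle r_1,\chi w\rangle\le-c\sqrt\ell\). Since \(\Im\langle r_1,G_tr_1\rangle\ge0\), we get \(|\langle r_1,G_tr_2\rangle|\ge1\). This yields the required entry, and the same holds for vertical segments.

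Any two sites of \(A^\circ\) are connected by a bounded number of such segments and \(O(\ell^{2/3})\) edges of \(A^\circ\). Lemma \ref{bridge} applies to each edge. Erasing loops gives the chain.
\end{proof}

\subsubsection{Amplification}

Assume the hypotheses of Claim \ref{shortchains}. Let \(u=G_t\Gamma^{1/2}\delta_y\), and let \(G^S,u^S\) correspond to adding \(\kappa1_S\). By the resolvent identity and Claim \ref{interior}, \(g^o(Q_1,y)\le C\|u\|_A^2\).

Cut \(\psi\) off outside \(\{|x|\le\ell/8+1\}\). The image of the result under \(H\) is supported in \(A\) and has entries \(O(e^{-b\ell/8})\). Since \(\psi(0)\ne0\),
\[\Lambda:=\max_{x\in A}|G_t(0,x)|\ge e^{b\ell/9}.\]
By \eqref{inward} and Claim \ref{shortchains} there is a chain \(x_1,\ldots,x_m\), with \(m\le\ell^{3/4}\), such that \(|u(x_1)|\ge c\max_A|u|\) and \(|G_t(0,x_m)|\ge c\Lambda\). Put \(x_{m+1}=0\). By \eqref{typical} and the choice of \(\kappa\), for every \(S\) contained in the chain we have \(|G^S(x_{j+1},x_j)|\ge|G_t(x_{j+1},x_j)|/2\).

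If \(S\subset\{x_1,\ldots,x_{j-1}\}\) and \(S'=S\cup\{x_j\}\), then
\[u^{S'}(x_{j+1})-u^S(x_{j+1})=-\kappa\,G^{S'}(x_{j+1},x_j)\,u^S(x_j).\]
One of the two terms on the left is at least half the right side in modulus. By induction there is a set \(S\) with
\[|u^S(0)|\ge\eta^{Cm}\Lambda\max_A|u|\ge e^{b\ell/10}\|u\|_A .\]

Solving the equation column by column across \(Q_0\) shows that \(\|G^S_{Q_1Q_1}\|\le e^{C\ell}\) and \(\|u^S\|_{Q_1}\le e^{C\ell}\|u\|_A\). If \(C_1\) is large, the perturbations of size \(\gamma_\ell\) therefore change \(u^S(0)\) by at most \(\|u\|_A\). The set \(S\) has probability \(e^{-o(\ell)}\). Hence, given a good potential on \(\partial Q\), the expectation of \(g(x_Q,y)\) is at least \(\gamma_\ell e^{c_1\ell}g^o(Q_1,y)\). With \eqref{notgood} this proves property 3.\qed

\section{Proof of Proposition \ref{laws}}

On a square of side \(\ell\) let \(P_\theta\) be the product of the laws \(\theta\delta_{-i}+(1-\theta)\rho\). Give the tiles independent potentials with law
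\[\nu(\theta,p,d,q)=\big(P_\theta+p(\pi_\ell-\beta_\ell)+d(\bar\pi_\ell-\beta_\ell)\big)^{\otimes4}+q(\pi_{2\ell}-\beta_{2\ell}).\]
Either \(p=d=q=0\), or all four parameters lie in \([0,e^{-\ell^5}]\). In the second case we call the parameters \emph{small}, and then \(\nu\ge P/2\). In both cases \(\nu\) is a probability. Let \(\en\) be the expected energy of \(f\), which is a polynomial in the parameters.

For each window fix \(x_{\Wi}\in\Wi\), let \(\Di_{\Wi}\) be the part of \(\Di=\Di(f)\) coming from its edges, and give each source the weight \(\omega_y=|f(y)-f(x_{\Wi})|^2\). Windows are connected and \(\sum_yg(x,y)=1\). So for \(x\in\Wi\) and any potential,
\begin{equation}\label{sources}
F_x\lesssim\Di_{\Wi}+\sum_y\omega_yg(x,y)\lesssim\Di_{\Wi}+F_x .
\end{equation}
Define \(\J=\sum_{\Wi}\big(\Di_{\Wi}+\E\sum_y\omega_y\mathsf M(\Wi)\big)\), with one term for each tile.

\begin{lemma}[Errors are controlled by the energy]\label{errors}
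One has \(|\partial_\theta\en|+|\partial_p\en|+|\partial_q\en|\le e^{C\ell^4}\J\). For small parameters,
\[|\partial_d\en|\lesssim\gamma_\ell\J,\qquad(p\gamma_\ell+q\gamma_{2\ell})e^{c_1\ell}\J\lesssim\en+\Di .\]
\end{lemma}

\begin{proof}
Each derivative is a sum, over sites or over squares, of differences estimated in Lemma \ref{onesite}. In each term the law of the rest of the window satisfies the hypothesis of Lemma \ref{flux}(d) with \(K=e^{C\ell^4}\). The first bound follows from that lemma, \eqref{sources}, and property 2 of the traps.

For small parameters the law of a window is at most \(P+\nu'\), where \(\nu'\) satisfies the hypothesis of Lemma \ref{flux}(d) with \(K=e^{-\ell^5/2}\). The same holds for the law off \(Q\) in the term of \(\partial_d\en\) belonging to a square \(Q\). So the expected flux into an open set \(N\) is at most
\begin{equation}\label{nearly}
\mathsf M(N)+e^{-\ell^5/2}\mathsf M(\Wi)\lesssim\mathsf M(\Wi).
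\end{equation}
With \(N=Q\), property 2 and Lemma \ref{onesite} give the bound on \(\partial_d\en\).

Let \(J_x\) be the expectation of \(F_x\) when \(x\) is made open. The law of a window is at least \(cP\), so Lemma \ref{flux}(b) and \eqref{sources} give \(\J\lesssim\Di+\sum_xJ_x\).

We estimate \(J_x\) in the window of the tile containing \(x\). By \eqref{nearly}, Lemma \ref{flux}(a,c) and property 3, the expected flux into the open site \(x\) is
\[\lesssim\eta\mathsf M(\Wi)+\gamma_\ell^{-1}e^{-c_1\ell}\sum_{Q\subset\Wi}\E_Q\,g(x_Q,y).\]
Here \(\E_Q\) refers to the law \(\pi_\ell\) on \(Q\) and \(P\) on the rest of \(\Wi\). The actual law of \(\Wi\) is at least \(cp\) times this one. Summing with \eqref{sources},
\[\J\lesssim\Di+\eta\J+(p\gamma_\ell e^{c_1\ell})^{-1}(\en+\Di).\]
The term \(\eta\J\) is absorbed for large \(\ell\), because \(\eta\) is smaller than any power of \(1/\ell\). The same argument with squares of side \(2\ell\) gives the bound involving \(q\).
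\end{proof}

We now list the steps. The \emph{error} of a step is a bound on the change of \(\log(\en+\Di)\) between \(\tilde\nu_k\) and \(\nu_{k+1}\). No probe is marked unless we say so.

Fix a large \(\ell=\ell_0\) and start from \(\theta=1\), \(p=d=q=0\). Lower \(\theta\) to \(e^{-\ell^5}\), raise \(p\) to \(e^{-\ell^5}\), and then lower \(\theta\) to zero. In the first two steps each window is open with probability bounded below, so \(\J\le C(\en+\Di)\). In the third, the same holds by Lemma \ref{errors}. These steps therefore have bounded error.

For \(\ell=\ell_0,2\ell_0,4\ell_0,\ldots\) we perform the following cycle, starting from \(p=e^{-\ell^5}\) and \(\theta=d=q=0\). The errors are given by Lemma \ref{errors}.
\begin{enumerate}
\item Raise \(q\) to \(e^{-32\ell^5}\). The error is at most \(e^{-\ell^5}\).
\item Replace \(p\) by \(p'=e^{-\sqrt\ell}p\), and do this \(\lceil33\ell^{9/2}\rceil\) times. In each such step mark every probe with \(\Gamma_x=\gamma_\ell\) independently with probability \(1-p'/p\). Closing the marked probes gives \(\nu(0,p',p-p',q)\). Lowering \(d\) to zero shows that the error is at most \(e^{-c_1\ell/2}(p-p')/p'\).
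\item Now \(p\le e^{-34\ell^5}\). Lower it to zero. The error is at most \(e^{-\ell^5}\).
\end{enumerate}
The resulting law is \(P+e^{-(2\ell)^5}(\pi_{2\ell}-\beta_{2\ell})\), which starts the next cycle.

The errors are summable, and closing probes does not increase the expected energy. This proves property 2. Subdividing a step does not increase the total error, and makes the individual errors as small as we like. Subdividing finitely many steps therefore gives property 3 with the same \(D\). Finally, during the cycle of \(\ell\) one has \(k\le C_\epsilon+C\ell^{9/2}\), and a tile is within \(Ce^{-\ell^5}\) of \(P\). Together with property 1 of the traps, this gives property 1.\qed

\part{Localization}

In this part all lengths \(L,R,w\) are powers of two, and are at least the size of the tiles of the laws under consideration. Constants may depend on \(D\), but not on \(k\) or on the \(\epsilon\) of Proposition \ref{laws}.

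\section{Transmission between distant leads}

An \emph{\(L\)-domain} is a finite union \(\Omega\) of squares of the grid \(L\Z^2\), with a lead on every boundary edge. Write \(G^\Omega\) and \(B^\Omega\) for its Green function and network. Define
\[\tau_k(L)=\sup_\Omega\E_{\nu_k}\|B^\Omega_{S'S}\|_2^{1/2},\]
where \(\Omega\subset D_{16L}(0)\) is an \(L\)-domain, \(S\) is the set of leads in \(D_L(0)\), and \(S'\) is the set of leads outside \(D_{8L}(0)\).

If we freeze the potential in one or two squares and regard them as holes, the rest of a domain is in the setting of Section \ref{systems}. A \emph{cut edge} is an edge of the domain with exactly one end in a hole.

\begin{lemma}[A bound independent of the volume]\label{apriori}
Freeze the potential in the holes, and let \(u,u'\) be vectors of norm at most one supported on the ends of cut edges. Then \(\P_{\nu_k}(|u'^TGu|>\lambda)\le C/\lambda\).
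\end{lemma}

\begin{proof}
By polarization we may assume that \(u=u'\) is real. Put \(\phi=u^TGu\).

First suppose that the sites outside the holes are open. The outer end \(x'\) of a cut edge \((x,x')\) has only one neighbor in the holes, so \(\delta_x-H\delta_{x'}\) is supported on open sites and leads. Hence \(u=Hu_1+u_2\), where \(u_1,u_2\) have bounded norm and are supported there. It follows that \(|\phi|\le C\) in this case.

Add two sites \(*,*'\) with diagonal entry \(-i\), each coupled by the vector \(u/\sqrt{2\lambda}\). Then
\[B_{**'}=\frac{\phi}{\phi+i\lambda},\qquad B_{**}=\frac{-i\lambda}{\phi+i\lambda}.\]
So \(\En_0(1_*)\le C/\lambda\), while \(\En(1_*)\ge1/2\) whenever \(|\phi|>\lambda\). Since \(\Di(1_*)=0\), property 2 of Proposition \ref{laws} gives the result.
\end{proof}

Let \(\sigma_k(L)\) be the supremum of \(\E_{\nu_k}|u'^TGu|^{1/2}\) in the following situation. The \(L\)-domain lies in \(D_{16L}(0)\). The holes are \(D_{2L}(0)\) and \(D_{2L}(b)\), with \(b\in L\Z^2\) and \(|b|\ge7L\), and carry any frozen potential. The vectors \(u,u'\) are real, have norm at most one, and are supported on the ends of the cut edges of the first and second hole respectively.

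\begin{lemma}[Renormalization]\label{renormalization}
There is \(C_0\ge1\) such that \(\tau_k(8L)\le C_0\tau_k(L)^2\) and \(\tau_k(L)\le C_0\sigma_k(L)\).
\end{lemma}

\begin{proof}
Let \(\Omega'=\Omega\cap D_r(a)\), regarded as a domain. It has a new lead \(e\) on each cut edge \((x,x')\), where \(x\) is the inner end. Let \(s\) be a site or lead of \(\Omega\) in \(D_r(a)\), let \(\psi=G^{\Omega'}\delta_s\), and let \(\tilde\psi\) be \(\psi\) with the new leads dropped. Since \(\psi(x)=i\psi(e)\),
\begin{equation}\label{moving}
G^\Omega\delta_s=\tilde\psi+G^\Omega Q\delta_s,\qquad Q\delta_s=\sum_e\psi(e)(\delta_x-i\delta_{x'}).
\end{equation}
The operator \(Q\) depends only on the potential in \(D_r(a)\).

Let \(S,S'\) be sets of leads in \(D_L(a)\) and \(D_L(b)\), where \(a,b\in L\Z^2\), and suppose that \(D_r(a)\) and \(D_r(b)\) are at least two tiles apart. Applying \eqref{moving} twice gives \(G_{S'S}=Q'^TGQ\), where \(Q\) and \(Q'\) are independent.

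For independent standard Gaussian vectors \(\xi,\xi'\) and any matrix \(M\), one has \(\E|\xi'^TM\xi|^{1/2}\ge c\|M\|_2^{1/2}\). Therefore
\[\E\|B_{S'S}\|_2^{1/2}\le C\,\E\|Q\|_2^{1/2}\,\E\|Q'\|_2^{1/2}\,\sup\E|u'^TGu|^{1/2},\]
where the supremum is over frozen potentials and real unit vectors on the cut edges of the two holes. By Lemma \ref{apriori} it is bounded.

Split the sets of leads in the definition of \(\tau_k(8L)\), or of \(\tau_k(L)\), into a bounded number of such pieces. In the first case take \(r=16L\), so that \(\E\|Q\|_2^{1/2}\le C\tau_k(L)\). In the second take \(r=2L\). Then \(\E\|Q\|_2^2\le C\), by Proposition \ref{laws} and \eqref{initial} applied to a cutoff function. The same bounds hold for \(Q'\).
\end{proof}

\section{Passing from one law to the next}

\begin{proposition}[Induction step]\label{induction}
Suppose that \(\epsilon\) in Proposition \ref{laws} is small enough and that \(L\) is large enough. If \(\tau_k(L)\le1/2C_0\), then \(\tau_{k+1}(R)\le1/2C_0\) for some \(2L\le R\le CL\log^3L\).
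\end{proposition}

The hypothesis makes thin walls of the medium \(\nu_k\) opaque. We keep a grid of such walls, close the marked probes between them, and find a scale at which coarsening the grid loses almost no energy. Proposition \ref{core} then shows that the cells of the grid are insulating.

\subsection{Screens}

By Lemma \ref{renormalization} there is \(w_0=8^jL\le CL\log^3L\) with \(\tau_k(w_0)\le L^{-1000}\). Let \(w=64w_0\).

Let \(z\) be an end of an edge joining two tiles of a \(w_0\)-domain \(\Omega\). Choose \(a\in w_0\Z^2\) with \(z\in D_{w_0}(a)\), let \(\Omega_z=\Omega\cap D_{32w_0}(a)\), and let \(S\) be the set of its leads on the boundary of this square. Split \(S\) into a bounded number of pieces and apply \eqref{moving} with \(r=16w_0\) to each. Lemma \ref{apriori}, with the tile of \(z\) as the second hole, gives
\begin{equation}\label{parametrix}
\E_{\nu_k}\|1_SG^{\Omega_z}\delta_z\|^{1/2}\le CL^{-1000}.
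\end{equation}

Consider a system with at most \(L^5\) sites and a square \(\Lambda\) with corners in \(w\Z^2\). Let \(\Lambda_j\) be the part of the system at depth greater than \(jw\) in \(\Lambda\). We call \(\Lambda\) a \emph{screen} if two conditions hold:
\begin{itemize}
\item In \(\Lambda\setminus\Lambda_2\) the system coincides with a \(w\)-domain, whose potential has law \(\nu_k\) and is independent of the rest.
\item No entry of \(H\) joins \(\Lambda_2\) to the outside of \(\Lambda\).
\end{itemize}
Let \(G^\Lambda,B^\Lambda\) refer to the part of the system in \(\Lambda\), with leads on the edges leaving it.

\begin{lemma}\label{screen}
For a screen, \(\E\|1_{\Lambda_2}(B-B^\Lambda1_{\Lambda_1})\|_2^2\le L^{-100}\).
\end{lemma}

\begin{proof}
One has \(1_{\Lambda_1}G-G^\Lambda1_{\Lambda_1}=G^\Lambda[H,1_{\Lambda_1}]G\), and the commutator involves only ends \(z\) of edges leaving \(\Lambda_1\).

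For a boundary site \(z\) of a tile in \(\Lambda\setminus\Lambda_2\), property 1 of Proposition \ref{laws} gives \(\P(|G(z,z)|>\lambda)\le C/\lambda\). Also \(\|\Gamma^{1/2}G\delta_z\|^2=\Im G(z,z)\). The same holds for \(G^\Lambda\). So, outside an event of probability \(L^{-250}\), all these vectors have norm at most \(L^{150}\) and all the vectors in \eqref{parametrix} have norm at most \(L^{-1000}\).

For an end \(z\) of an edge leaving \(\Lambda_1\), the set \(\Omega_z\) lies well inside \(\Lambda\setminus\Lambda_2\). Hence \eqref{moving} gives \(\|1_{\Lambda_2}\Gamma^{1/2}G^\Lambda\delta_z\|\le L^{-800}\). This proves the bound outside the exceptional event. On that event the squared norm is at most \(4L^5\).
\end{proof}

Thus, up to errors which we call negligible, conductances from \(\Lambda_2\) end in \(\Lambda\) and agree with those of \(B^\Lambda\).

\subsection{An insulating scale}

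By \emph{\(R\)-closing} we mean closing the marked probes at depth greater than \(4w\) in the squares of the grid \(R\Z^2\). After \(R\)-closing, and away from the holes, each of these squares is a screen. Each site at depth at most \(2w\) also lies in the central \(w\)-square of a screen of side \(5w\). So up to negligible errors its conductances have range at most \(3w\).

Let \(f\) be \(\lambda\)-Lipschitz, and constant on and near each hole, and let \(4w\le r\le R\). Let \(\sum'\) denote the sum over pairs with \(|x-y|\le r\) and with \(x\) within distance \(r\) of the lines of the grid \(R\Z^2\). After \(R\)-closing an \(R\)-domain,
\begin{equation}\label{thin}
\E\sum{}'g(x,y)|f(x)-f(y)|^2\le C\lambda^2|\Omega|\,r/R .
\end{equation}
To see this, let \(\chi\) be a \(1/r\)-Lipschitz cutoff which equals one within \(2r\) of the lines and vanishes beyond \(3r\), and set \(\chi=1\) in the holes. The sum is at most a constant times the energy of \(\lambda r\chi e^{if/\lambda r}\). Proposition \ref{laws}, \eqref{initial} and Lemma \ref{starmesh} bound the expectation of this energy.

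\begin{lemma}\label{insulating}
Given \(\epsilon_1>0\), for large \(L\) there is \(w/\epsilon_1\le R\le C(\epsilon_1)w\) such that, after \(R\)-closing a square \(\Lambda\) of the grid \(R\Z^2\), the variable
\[Y_\Lambda=R^{-4}\sum_{x,y}|B^\Lambda_{xy}|^2|x-y|^4\]
satisfies \(\E\min(1,Y_\Lambda)\le\epsilon_1\).
\end{lemma}

\begin{proof}
Let \(K\) be a large power of two and \(R_j=K^jw\). For a square of side \(R_j\), consider the sum of the energies of the two coordinate functions, divided by \(R_j^2\). Let \(\tilde a_j\) be its expectation after \(R_{j-1}\)-closing, and \(a_j\) its expectation after \(R_j\)-closing. Then \(0\le a_j\le\tilde a_j\le C\).

By Lemma \ref{screen}, the pairs with a site at depth greater than \(2w\) in a square of side \(R_{j-1}\) contribute at most \(a_{j-1}\) to \(\tilde a_j\), up to a negligible error. The other pairs are covered by \eqref{thin} with \(r=4w\). Hence \(\tilde a_j\le a_{j-1}+CK^{1-j}\) for \(2\le j\le n\), once \(L\) is large in terms of \(K\) and \(n\). For one of these values of \(j\),
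\[\tilde a_j-a_j\le C/n+C/K .\]

Take the network of the square of side \(R_j\) after \(R_{j-1}\)-closing. Let \(\Cl\) be the set of sites still to be closed in the \(R_j\)-closing, and let \(f\) be a coordinate rescaled to \([0,1]\). Then
\[\E\En(f)\le C,\qquad\E\df\le C/n+C/K,\qquad\E\En_4(f)\le C/K^2 .\]
The last bound holds because, up to negligible errors, conductances have range at most \(R_{j-1}\). By Markov's inequality, Proposition \ref{core} applies with probability close to one when \(K\) and \(n\) are large. Take \(R=R_j\).
\end{proof}

\subsection{Proof of Proposition \ref{induction}}

Let \(R\) be given by Lemma \ref{insulating}. By Lemma \ref{renormalization} it suffices to make \(\sigma_{k+1}(R)\) small.

Take a domain, holes, and vectors \(u,u'\) as in the definition of \(\sigma_{k+1}(R)\). Add sites \(*,*'\) with diagonal entry \(-i\), coupled by \(u\) and \(u'\) respectively, and regard them as located at the centers of the holes. Let \(f\) be a \(1/R\)-Lipschitz function with values in \([0,1]\), equal to zero on \(D_{3R}(0)\) and to one on \(D_{3R}(b)\).

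Start with the law \(\nu_k\) outside the holes and perform the \(R\)-closing. Let \(\Cl\) be the set of remaining marked probes; they lie within \(4w\) of the grid lines. The squares \(D_{3R}(0)\) and \(D_{3R}(b)\) are screens. So the sites at depth greater than \(2w\) in them contribute negligibly to \(\En(f)\).

For the other sites use the screens described above, and apply \eqref{thin} with \(r=\epsilon_1^{1/4}R\). Treating separately the pairs at distance more and less than \(r\), we get
\[\En_4(f)+\En_{\Cl}\le C\epsilon_1^{-1/2}\sum_\Lambda Y_\Lambda+Y',\qquad\E Y'\le C\epsilon_1^{1/4},\]
where the sum is over a bounded number of squares of side \(R\).

Closing \(\Cl\) produces the law \(\tilde\nu_k\). Since \(g(*,*')\le\min(1,\En_4(f))\), Lemmas \ref{greedy} and \ref{insulating} give \(\E_{\tilde\nu_k}g(*,*')\le C\epsilon_1^{1/4}\). Moreover
\[4g(*,*')=\En(1_*)+\En(1_{*'})-\En(1_*+1_{*'}),\]
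and these three functions have \(\Di=0\) and \(\En_0\le4\). So property 3 of Proposition \ref{laws} gives
\[\E_{\nu_{k+1}}g(*,*')\le C\epsilon_1^{1/4}+3\epsilon .\]

Let \(\Psi\) be the \(2\times2\) matrix of the Green function, without the added sites, between the vectors \(u\) and \(u'\). Then
\[|B_{**'}|=\frac{2|u'^TGu|}{|\det(i+\Psi)|}\ge\frac{2|u'^TGu|}{(1+\|\Psi\|)^2}.\]
By Lemma \ref{apriori}, \(\P(\|\Psi\|>\lambda)\le C/\lambda\). It follows that \(\E_{\nu_{k+1}}|u'^TGu|^{1/2}\) tends to zero with \(\epsilon\) and \(\epsilon_1\), uniformly in all the other choices.\qed

\section{Proof of Theorems \ref{gaptheorem} and \ref{localizationtheorem}}

For a finite set \(X\) write \(G_X=(\Delta_X+V-E)^{-1}\), with no leads.

\subsection{Decay in one square}

Under \(\nu_0\) we have \(\Gamma=1\), so the Green function decays exponentially by the Combes--Thomas argument. Hence \(\tau_0(L_0)\le1/2C_0\) for large \(L_0\). Proposition \ref{induction} now gives lengths \(L_k\to\infty\) with
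\[\tau_k(L_k)\le1/2C_0,\qquad\log L_k=O(k\log k).\]

Take \(k\) large and \(L=L_k\). Put \(R=32w_0\le L^2\) and \(\Lambda=D_R(0)\). By property 1 of Proposition \ref{laws}, the laws \(\nu_k\) and \(P\) on \(\Lambda\) are within \(L^{-1000}\) in total variation. So \eqref{parametrix} shows that, with \(P\)-probability at least \(1-L^{-400}\), the restriction of \(G^\Lambda\delta_0\) to the leads has norm at most \(L^{-1000}\).

As in \eqref{moving}, \(G_\Lambda\delta_0=\tilde\psi+G_\Lambda\sum_e\psi(e)\delta_x\), and \(|\tilde\psi(x)|=|\psi(e)|\) on \(\partial\Lambda\). By \eqref{twosite} and the Cauchy--Schwarz inequality,
\begin{equation}\label{onesquare}
\E|G_\Lambda(0,x)|^{1/4}<R^{-25}\quad\text{for all }x\in\partial\Lambda .
\end{equation}
Here \(R\) may be taken arbitrarily large. By \eqref{twosite} the left side is continuous in the energy, so \eqref{onesquare} holds in a neighborhood of \(E\).

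\subsection{Exponential decay}

\begin{lemma}\label{decay}
Let \(I\subset\mathcal S\) be compact. Let \(X\) be a square in \(\Z^2\), or a cylinder \(\{1,\ldots,n\}\times\Z/W\Z\) with \(W\ge W_0(I)\). Then for \(E\in I\)
\[\E|G_X(x,y)|^{1/4}\le C\exp\big(-c\min(|x-y|,\operatorname{dist}(x,\partial X))\big),\]
where \(C,c\) depend only on \(\rho\) and \(I\).
\end{lemma}

\begin{proof}
By compactness we may assume that \eqref{onesquare} holds on \(I\) for one large \(R\). Suppose that \(D_{R+3}(x)\) lies in \(X\) and does not contain \(y\). Let \(Y_j=D_{R+j}(x)\setminus D_{R+j-1}(x)\) and \(\psi=G_X\delta_y\).

Let \(\psi^o\) be the solution with source \(\delta_y\) on \(X\setminus D_{R+1}(x)\), with \(Y_2\) open. It is independent of the potential in \(D_{R+2}(x)\). Extending it by zero, we have \(\psi=\psi^o-G_Xr\), where \(r\) is supported in \(Y_1\cup Y_2\) and \(|r(v)|\le C(1+|V_v|)\|\psi^o\|_{Y_2}\). Summing over the edges \((s,s')\) leaving \(D_R(x)\),
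\[\psi(x)=\sum_{(s,s')}\sum_vG_{D_R(x)}(x,s)\,G_X(s',v)\,r(v).\]
Average first over \(V_{s'}\) and \(V_v\), using \eqref{twosite}. By independence and \eqref{onesquare},
\[\E|\psi(x)|^{1/4}\le CR^{-23}\,\E\|\psi^o\|_{Y_2}^{1/4}.\]

The Green function has norm at most one on the open set \(Y_2\), so
\[\|\psi^o\|_{Y_2}\le C\big(1+\max_{Y_2}|V|\big)\|\psi\|_{Y_1\cup Y_2}.\]
The event \(\max_{Y_2}|V|\le CR\) has probability at least \(1/2\) and is independent of \(\psi^o\). Hence, for large \(R\),
\[\E|\psi(x)|^{1/4}\le\tfrac12\max_{v\in D_{R+2}(x)}\E|\psi(v)|^{1/4}.\]
Iterating this inequality and ending with \eqref{twosite} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{gaptheorem}}

Let \(G_n(j,j')\) denote the \(W\times W\) blocks of the Green function of the cylinder of length \(n\). The resolvent identity gives
\[G_{2n}(1,2n)=-G_n(1,n)\,G_{2n}(n+1,2n).\]
By \eqref{twosite}, Lemma \ref{decay} and the Borel--Cantelli lemma, almost surely \(\|G_{2n}(1,2n)\|\le e^{-cn}\) for all large \(n\). The constant \(c\) does not depend on \(W\).

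Let \(M\) be the product of the first \(2n\) transfer matrices and \(M_{11}\) its upper left block. A solution which vanishes on layer \(0\) satisfies \(\psi_{2n+1}=M_{11}\psi_1\) and \(\psi_1=-G_{2n}(1,2n)\psi_{2n+1}\). So every singular value of \(M_{11}\) is at least \(e^{cn}\), and therefore so is the \(W\)-th singular value of \(M\). Thus \(\chi_W\ge c/2\).\qed

\subsection{Proof of Theorem \ref{localizationtheorem}}

Let \(I\) be a bounded open interval whose closure lies in \(\mathcal S\), and let \(\Pi_E\) be the eigenprojections of the model in a square \(X\). Write
\[G_X(x,x)=\frac1{V_x-\Sigma(E)},\qquad G_X(y,x)=\Psi(E)G_X(x,x),\]
where the rational functions \(\Sigma,\Psi\) do not depend on \(V_x\). For almost every \(V_x\), the eigenvalues with \(\Pi_E(x,x)>0\) are the roots of \(\Sigma(E)=V_x\). At these roots \(\Pi_E(x,x)=1/\Sigma'(E)\) and \(\Pi_E(y,x)=\Psi(E)\Pi_E(x,x)\).

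Let \(Q_s=\sum_{E\in I}\Pi_E(x,x)|\Psi(E)|^s\). Then \(Q_2\le1\), so \(Q_1\le Q_{1/4}^{4/7}\) by H\"older's inequality. Change variables from \(V_x\) to \(E\), and use \(\rho(\Sigma)\le C\int\rho(v)|v-\Sigma|^{-1/4}dv\). This gives
\[\E Q_{1/4}=\E\int_I|\Psi|^{1/4}\rho(\Sigma)\,dE\le C\int_I\E|G_X(x,y)|^{1/4}\,dE .\]

The quantity \(Q_1\) is the total variation on \(I\) of the spectral measure of the pair \(\delta_x,\delta_y\). Let \(X\) increase to \(\Z^2\). The operators converge in the strong resolvent sense, and total variation on an open set is lower semicontinuous. By Fatou's lemma and Lemma \ref{decay}, the corresponding total variation \(Q(x,y)\) for \(H\) satisfies
\[\E Q(x,y)\le Ce^{-c|x-y|}.\]
Covering a compact subset of \(\mathcal S\) by finitely many such intervals gives the first assertion.

Almost surely, for each \(x\) the function \(Q(x,\cdot)\) decays exponentially. The orbit of \(1_I(H)\delta_x\) under \(e^{-itH}\) is then relatively compact, so the spectrum in \(I\) is pure point. Each eigenspace is spanned by the projections of the vectors \(\delta_x\), and these are dominated by \(Q(x,\cdot)\).

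Countably many intervals cover \(\mathcal S\). The rest of the spectrum is a fixed countable set, and a fixed energy is almost surely not an eigenvalue \cite[Chapter 3]{AW}. Orthonormalizing in each eigenspace gives the required basis.\qed

\end{document}
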